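\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmBV}{Theorem BV}
\newtheorem*{thmB}{Theorem 1B}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\K}{\mathbf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\by}{\mathbf y}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\ex}{ex}

\title{\bf On the expansions of algebraic numbers:\\ the optimal exponent in the quantitative Ridout theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ be an irrational real algebraic number and let $b\ge2$ be an integer. We prove that only $O(\eps^{-1}\log(2/\eps))$ rational numbers $p/b^n$ lie within $b^{-(1+\eps)n}$ of $\alpha$. The previous bound had $\eps^{-3}$ in place of $\eps^{-1}$. For denominators composed of $s$ given primes we obtain $O(\eps^{-s}\log(2/\eps))$, and we show that there is no $\alpha$ for which the exponent $s$ can be lowered. These results follow from a bound for the product of the exponents of several approximations, whose proof uses neither Roth's lemma nor the Subspace Theorem.
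\end{abstract}

\section{Introduction}

Let $b\ge 2$ be an integer and let $\alpha$ be an irrational real algebraic number. Since Borel \cite{Bor}, the digits of $\alpha$ in base $b$ are expected to look like those of a random number. The basic result in this direction is due to Ridout \cite{Rid}: for every $\eps>0$, the inequality
\begin{equation}\label{rid}
\Bigl|\alpha-\frac p{b^n}\Bigr|\le b^{-(1+\eps)n}
\end{equation}
has finitely many solutions. In particular, it happens only finitely often that the $n$-th digit is followed by $\eps n$ zeros. Ferenczi and Mauduit \cite{FM} deduced from Ridout's work that the expansion of $\alpha$ is not Sturmian. Adamczewski and Bugeaud \cite{AB} used its extension to higher dimension, the Subspace Theorem, to show that this expansion has superlinear block complexity.

The subsequent refinements of such statements \cite{BE,Ste} depend on counting the exceptional approximations as $\eps$ tends to $0$. For a random $\alpha$ and a fixed base, the expected number of solutions of \eqref{rid} is of order $1/\eps$. For algebraic $\alpha$, the known bounds are much larger. The first count for Roth's theorem, by Davenport and Roth \cite{DR}, was exponential in $\eps^{-2}$, and Bombieri and van der Poorten \cite{BvdP} obtained a polynomial one. The best published bound for \eqref{rid} that we know is due to Bugeaud and Evertse \cite[Corollary 5.2]{BE}. If $\alpha$ has degree $d$, then at most
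\begin{equation}\label{be}
2^{32}(1+\eps^{-1})^3\log(6d)\,\log\bigl((1+\eps^{-1})\log (6d)\bigr)
\end{equation}
rational numbers above an explicit height satisfy \eqref{rid}.

The exponent $3$ has two sources. Roth's auxiliary polynomial needs about $\eps^{-2}$ variables. A further factor $\eps^{-1}$ is spent on selecting solutions of widely separated heights, as Roth's lemma requires. The first of these losses is also present in the interval theorems of Evertse and Ferretti \cite{EF} and of Stephan \cite{Ste}, and it is identified in \cite{Ste} as the limit of the method.

Here we work with about $\eps^{-1}\log(1/\eps)$ variables and need no wide separation. This replaces the exponent $3$ by $1$ (Theorem 1). More generally, we determine the exact exponent of $1/\eps$ when the denominators are composed of $s$ given primes (Theorem 2). It is the same for every irrational real algebraic number as for almost every real number. Both results come from a statement over number fields (Theorem 4), which bounds the product of the exponents of $k$ approximations by a power of $k$. We do not improve the known bounds for the block complexity; the limits of the method are discussed at the end.

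Section 2 contains the main statements, and Section 3 collects definitions and classical tools. The product bound is stated and proved in Section 4, and the main results are derived from it in Section 5. Section 6 treats $p$-adic numbers, and Section 7 contains some final comments.

\section{Main results}

We write $h(\alpha)$ for the absolute logarithmic Weil height of $\alpha$.

\begin{theorem}
There is an absolute constant $C$ with the following property. Let $\alpha$ be a real algebraic number of degree $d\ge2$, let $b\ge2$ be an integer and let $0<\eps\le1$. Then the number of distinct rational numbers $p/b^n$, with $n\ge1$, that satisfy \eqref{rid} is at most
\[
\frac C\eps\Bigl(d\log\frac{2d}\eps+\log\bigl(1+h(\alpha)\bigr)\Bigr).
\]
\end{theorem}

The bound counts all solutions, small and large, and it does not depend on $b$. It is weaker than \eqref{be} as a function of $d$. As a function of $\eps$ it is optimal up to the logarithm, as the next theorem and the example in Section 7 show.

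Let $\mathcal P$ be a set of $s\ge1$ prime numbers. Consider the reduced fractions $p/q$ with $q>1$ and with all prime factors of $q$ in $\mathcal P$. We define the \emph{excess} of such a fraction by
\[
|\alpha-p/q|=q^{-1-\ex(p/q)},
\]
and we let $N_{\mathcal P}(\alpha,\eps)$ be the number of these fractions whose excess is at least $\eps$. Ridout's theorem says that this number is finite.

\begin{theorem}
Let $\alpha$ be a real algebraic number of degree $d\ge2$. For $0<\eps\le1$ we have
\begin{equation}\label{upper}
N_{\mathcal P}(\alpha,\eps)\le \frac{C(s)}{\eps^{s}}\Bigl(d\log\frac{2d}\eps+\log\bigl(1+h(\alpha)\bigr)\Bigr),
\end{equation}
where $C(s)$ depends only on $s$. On the other hand,
\begin{equation}\label{lower}
\limsup_{\eps\to0}\ \eps^{s}N_{\mathcal P}(\alpha,\eps)>0 .
\end{equation}
The series $\sum\ex(p/q)^\tau$, taken over the fractions of positive excess, converges if and only if $\tau>s$.
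\end{theorem}

The last assertion also holds for almost every real $\alpha$. Indeed, our proof of divergence applies to every irrational number. For $\tau>s$, the mean value of the series over $\alpha\in[0,1]$ is $\ll\sum_q(\log q)^{-\tau}$, which is finite.

As a by-product, the method bounds the number of digit changes from below.

\begin{theorem}
Let $0.a_1a_2\ldots$ be the base-$b$ expansion of an algebraic number $\alpha$ of degree $d\ge2$. For large $N$, the number of $j\le N$ with $a_j\ne a_{j+1}$ is at least $c\,N^{1/(51d)}$, where $c>0$ depends only on $\alpha$ and $b$.
\end{theorem}

The bound \eqref{be} gives $(\log N)^{3/2}(\log\log N)^{-1/2}$ here \cite[Theorem 3.1]{BE}. Kaneko \cite{Kan} obtained a power of $N$ under a condition on the minimal polynomial of $\alpha$. For the number of nonzero binary digits, Bailey, Borwein, Crandall and Pomerance \cite{BBCP} have the better exponent $1/d$. We have not tried to optimize any numerical constant.

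\section{Heights, weights and filtrations}

\noindent\emph{Heights.}
Let $\K$ be a number field. If $v$ is the infinite place given by an embedding $\sigma$, put $\chi_v=[\K_v:\R]/[\K:\Q]$ and $|x|_v=|\sigma(x)|^{\chi_v}$. If $v$ lies above a prime $\ell$, put $\chi_v=0$ and normalize $|\cdot|_v$ so that $|x|_v=|x|_\ell^{[\K_v:\Q_\ell]/[\K:\Q]}$ on $\Q$. Then the product formula holds, $\sum_v\chi_v=1$, and
\[
|x_1+\dots+x_n|_v\le n^{\chi_v}\max_i|x_i|_v .
\]
For a nonzero finite family $\bx=(x_i)$ in $\K$, put $h_{\rm pr}(\bx)=\sum_v\log\max_i|x_i|_v$. This number is nonnegative and invariant under scaling. For any finite family put $h(\bx)=h_{\rm pr}(1,\bx)$. The height $h$ of a polynomial or a matrix is that of the family of its coefficients.

\medskip
\noindent\emph{Weights.}
Let $\bt=(t_1,\dots,t_k)$ with $0<t_1\le\dots\le t_k$. Write $\by=(y_1,\dots,y_k)$ and $\one=(1,\dots,1)$. For a multi-index $\be$, let
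\[
\partial^{\be}=\prod_{i=1}^k\frac1{e_i!}\Bigl(\frac\partial{\partial y_i}\Bigr)^{e_i}.
\]
For a polynomial $P(\by)$ and a scalar $\gamma$ we set
\[
\deg P=\max\{\bt\cdot\be:\ \by^{\be}\text{ occurs in }P\},\qquad
\ord_\gamma P=\min\{\bt\cdot\be:\ \partial^{\be}P(\gamma\one)\ne0\},
\]
with $\deg0=-\infty$ and $\ord_\gamma0=+\infty$. The ordinary total degree of $P$ is at most $(\deg P)/t_1$. The number $\mathcal N(x)$ of multi-indices with $\bt\cdot\be\le x$ satisfies
\begin{equation}\label{count}
\mathcal N(x)\sim\frac{x^k}{k!\,t_1\cdots t_k}\qquad(x\to\infty).
\end{equation}

\medskip
\noindent\emph{Filtrations.}
A filtration of a finite-dimensional vector space is a chain of subspaces. A basis is \emph{adapted} to it if each subspace of the chain is spanned by a part of the basis. We use the classical fact that any two filtrations have a common adapted basis.

Finally, if $\Gamma$ is a set of numbers, $m\Gamma$ denotes the set of sums of $m$ elements of $\Gamma$.

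\section{A product bound for approximations to algebraic numbers}

Let $\K$ be a number field and $S$ a finite set of places of $\K$. For each $v\in S$ let $\alpha_v\in\K$, and let $\mathcal A$ be the set of the $\alpha_v$. Fix an integer $d\ge\Card\mathcal A$ and a real number $h\ge\max(1,h(\mathcal A))$. To every place $v$ attach a real number $c_v\ge0$, zero for almost all $v$, such that
\[
\sum_{v\in S}c_v=\sum_{v\notin S}c_v=1 .
\]
Let $1\le t<u$. We say that an element $\beta$ of $\K\setminus\mathcal A$ \emph{covers} the interval $[t,u]$ if
\[
|\beta-\alpha_v|_v\le\exp(-c_vu)\quad(v\in S),\qquad
|\beta|_v\le\exp(c_vt)\quad(v\notin S).
\]
Thus $t$ measures the denominator of $\beta$, and $u$ measures the precision of the approximation. If $\beta$ covers an interval, it covers each of its subintervals.

\begin{theorem}
Let $[t_1,u_1],\dots,[t_k,u_k]$ be intervals with disjoint interiors, each covered by some element of $\K\setminus\mathcal A$. Then
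\[
\prod_{i=1}^k\frac{u_i}{t_i}\le h\,(10dk)^{50d}.
\]
\end{theorem}

\noindent\textbf{Remarks.}

$\bullet$ The bound does not depend on $\K$, $S$ or the $c_v$. The intervals may be adjacent or arbitrarily far apart. A power of $k$ is unavoidable, see Section 7.

$\bullet$ The proof constructs polynomials that turn the $k$ given approximations into a good approximation at \emph{every} large height, which is absurd. Lemmas 1 and 2 give such polynomials with no control of their coefficients. Lemma 3 replaces them by polynomials of small height.

$\bullet$ Positivity of line bundles was used in place of Roth's lemma by Esnault and Viehweg \cite{EV}, and tensor products of filtered spaces were used by Faltings and W\"ustholz \cite{FW}. Passing from an inequality on curves to the interpolation of jets, as in Lemma 2, is standard in the theory of Seshadri constants \cite[Chapter 5]{Laz}. With weighted degrees and widely separated weights, this passage is used in \cite{OAI}. The steps specific to the present proof are Lemmas 1 and 3.

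\medskip
We need the following form of Siegel's lemma, due to Bombieri and Vaaler \cite{BV}; see also \cite[Section 2.9]{BG}.

\begin{thmBV}
Consider a system of homogeneous linear equations over $\K$ in at most $M$ unknowns, whose matrix has height at most $h_0$. Its space of solutions has a basis $(\bx_j)$ such that
\[
\sum_j h_{\rm pr}(\bx_j)\le M\bigl(h_0+\tfrac12\log M+c_{\K}\bigr),
\]
where $c_{\K}$ depends only on $\K$.
\end{thmBV}

In Lemmas 1 to 4 we fix $0<\eps\le1$, put $\rho=1+\eps$, and use positive weights such that
\begin{equation}\label{spaced}
t_{i+1}\ge\rho\,t_i\qquad(1\le i<k).
\end{equation}
The phrase ``for large $W$'' means that $W$ exceeds a bound which may depend on all the other data.

We begin with a function field version of the problem. Let $\Gamma$ be a nonempty finite subset of $\C$ with
\begin{equation}\label{small}
\Card(k\Gamma)\le\rho^{k/4}.
\end{equation}
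Let $Y$ be a smooth connected projective complex curve, and let $y_1,\dots,y_k$ be rational functions on $Y$, not all constant. Write $v_P$ for the order of vanishing at $P\in Y$, and put
\[
a_P=\max\Bigl(0,\ \max_i\frac{-v_P(y_i)}{t_i}\Bigr).
\]
Put $z_P=\min_i v_P(y_i-\gamma)/t_i$ if $\by(P)=\gamma\one$ with $\gamma\in\Gamma$, and $z_P=0$ otherwise. Finally, let $a=\sum_Pa_P$ and $z=\sum_Pz_P$. Both sums are finite, and $a>0$.

\begin{lemma}
Under \eqref{spaced} and \eqref{small}, we have $z\le\rho^{1/4}a$.
\end{lemma}

\begin{proof}
Let $Z=\{P:z_P>0\}$, which we may assume to be nonempty. Let $\mathcal O$ be the ring of functions that are regular wherever $a_P=0$. For nonzero $f\in\mathcal O$ put
\[
\pi(f)=\max_{a_P>0}\frac{-v_P(f)}{a_P},\qquad \omega(f)=\min_{P\in Z}\frac{v_P(f)}{z_P}.
\]
Since $f$ has as many zeros as poles,
\begin{equation}\label{zp}
z\,\omega(f)\le a\,\pi(f).
\end{equation}
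Suppose that $\by$ takes a single value $\gamma\one$ on $Z$. Then \eqref{zp}, applied to a nonconstant $y_i-\gamma$, gives $z\le a$. We may therefore assume that $\by$ takes at least two values on $Z$. In that case no $y_i$ is constant.

For a set $E$ of indices, let $r(E)$ be the dimension of the span of the $y_i$, $i\in E$, modulo constants. Put $m=r([1,k])$. Let $i_1<\dots<i_m$ be the indices $i$ with $r([1,i])>r([1,i-1])$, and let $j_1<\dots<j_m$ be the indices $j$ with $r([j,k])>r([j+1,k])$. For every index $l$, the function $y_l$ is not constant, so
\[
\Card\{\nu:i_\nu\le l\}+\Card\{\nu:j_\nu\ge l\}=r([1,l])+r([l,k])\ge m+1 .
\]
Taking $l=j_\nu$ shows that $i_\nu\le j_\nu$. The same inequality shows that every $l$ lies in some interval $[i_\nu,j_\nu]$. Hence $\sum_\nu(j_\nu-i_\nu+1)\ge k$, and \eqref{spaced} gives
\begin{equation}\label{ratio}
\prod_{\nu=1}^m\frac{t_{j_\nu}}{t_{i_\nu}}\ge\rho^{k-m}.
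\end{equation}

The sums $\by(P_1)+\dots+\by(P_m)$ lie in an affine subspace $\mathbb A$ of $\C^k$ of dimension $m$. Both $(y_{i_\nu})$ and $(y_{j_\nu})$ are systems of coordinates on $\mathbb A$. These sums are Zariski dense in $\mathbb A$. Indeed, the differentials $dy_{i_\nu}$ are linearly independent over $\C$, so the Jacobian determinant of the sum map is not identically zero.

Assume that $z>\rho^{1/4}a$, and choose $\theta$ with $\rho^{1/4}<\theta<z/a$. By \eqref{ratio} and \eqref{small},
\[
\theta^m\prod_{\nu=1}^m\frac{t_{j_\nu}}{t_{i_\nu}}>\rho^{k/4}\ge\Card(m\Gamma).
\]
We count dimensions with \eqref{count}, in $m$ variables. For large $W$ we find a nonzero polynomial function $\Phi$ on $\mathbb A$ with two properties. Its weighted degree in the coordinates $y_{i_\nu}$ is at most $\theta W$. At each point $\gamma\one\in\mathbb A$ with $\gamma\in m\Gamma$, its weighted order in the coordinates $y_{j_\nu}-\gamma$ is at least $W$. By density,
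\[
F(P_1,\dots,P_m)=\Phi\bigl(\by(P_1)+\dots+\by(P_m)\bigr)
\]
is a nonzero element of $\mathcal O^{\otimes m}$.

The functions $f\in\mathcal O$ with $\pi(f)\le\theta W$ form, with $0$, a finite-dimensional space. Choose a basis of it adapted to the two filtrations defined by $\pi$ and $\omega$. Expand $F$ as a linear combination of tensors $f_1\otimes\dots\otimes f_m$ of basis elements. This is possible because $\pi(\by^{\be})\le\bt\cdot\be$, and for the same reason every tensor that occurs satisfies
\begin{equation}\label{poles}
\pi(f_1)+\dots+\pi(f_m)\le\theta W .
\end{equation}
Choose an occurring tensor for which $\sum_l\omega(f_l)$ is minimal, and put $w_l=\omega(f_l)$. We claim that $\sum_l w_l\ge W$.

Fix a local parameter $x_P$ at each $P\in Z$. To a function $f$ with $\omega(f)=w$ attach the vector in $\C^Z$ whose $P$-th entry is the coefficient of $x_P^{wz_P}$ in $f$. This entry is $0$ if $wz_P$ is not an integer. Since the basis is adapted to $\omega$, the vectors attached to the basis elements with a given value of $\omega$ are linearly independent. By minimality, only the tensors whose factors have $\omega$-values exactly $w_1,\dots,w_m$ contribute to the coefficient of $\prod_lx_{P_l}^{w_lz_{P_l}}$ in the expansion of $F$ at a point $(P_1,\dots,P_m)$ of $Z^m$. By linear independence, this coefficient is nonzero for at least one such point.

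At that point, give the local parameter of the $l$-th factor the weight $1/z_{P_l}$. Write $\by(P_l)=\gamma_l\one$ and $\gamma=\sum_l\gamma_l$. The $i$-th coordinate of the sum map, minus $\gamma$, has only terms of weight at least $t_i$. So $F$ has only terms of weight at least $W$. This proves the claim.

Now \eqref{zp} and \eqref{poles} give $zW\le z\sum_l\omega(f_l)\le a\sum_l\pi(f_l)\le a\theta W$. This contradicts $\theta<z/a$.
\end{proof}

\begin{lemma}
Let $\Gamma$ be a nonempty finite subset of $\K$ satisfying \eqref{small}. For large $W$, there is $\Theta_0\in\K[\by]$ such that
\[
\deg\Theta_0\le(1+\eps/4)W,\qquad \ord_\gamma(\Theta_0-\gamma)\ge W\quad(\gamma\in\Gamma).
\]
\end{lemma}

\begin{proof}
The conditions are linear equations over $\K$, so we may embed $\K$ in $\C$ and solve them over $\C$. Choose positive integers $g,g'$ with $\rho^{1/4}<g/g'<1+\eps/4$. It suffices to treat rational weights and to obtain the degree $(g/g')W+O(1)$. Indeed, we can replace the $t_i$ by rational numbers $\kappa_it_i$, where $1\le\kappa_1\le\dots\le\kappa_k$ are close to $1$, and this preserves \eqref{spaced}.

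Let $N$ be a positive integer such that every $N/t_i$ is an integer. Let $X$ be the closure of $\C^k$ in projective space under the embedding
\[
\by\mapsto\bigl(1:y_1:\dots:y_k:y_1^{N/t_1}:\dots:y_k^{N/t_k}\bigr).
\]
Let $\mathcal I$ be the ideal sheaf on $X$ that is generated by the $(y_i-\gamma)^{N/t_i}$ at each point $\gamma\one$ with $\gamma\in\Gamma$, and is trivial elsewhere. Let $X'\to X$ be the blow-up of $\mathcal I$. Denote by $E$ its exceptional divisor and by $H$ the pull-back of the hyperplane class.

The class $\rho^{1/4}H-E$ is nef. To see this, consider an irreducible curve in $X'$. If it is contracted in $X$, then $H$ has degree $0$ on it and $-E$ has positive degree. If its image lies in $X\setminus\C^k$, then it does not meet $E$. In the remaining case, we apply Lemma 1 to its normalization, on which $H$ has degree $Na$ and $E$ has degree $Nz$.

The class $nH-E$ is ample for large $n$, and the sum of a nef class and an ample class is ample \cite[Proposition 1.7.10 and Corollary 1.4.10]{Laz}. Hence $gH-g'E$ is ample. For large integers $m$, we have
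\[
H^1\bigl(X,\mathcal I^{mg'}(mg)\bigr)=H^1\bigl(X',\mathcal O_{X'}(m(gH-g'E))\bigr)=0 .
\]
The first equality is \cite[Lemma 5.4.24]{Laz}, and the second is Serre's vanishing theorem. Thus a section of $\mathcal O_X(mg)$ can be prescribed arbitrarily modulo $\mathcal I^{mg'}$. For large $m$, every such section is the restriction of a form of degree $mg$, so on $\C^k$ it is a polynomial of weighted degree at most $mgN$. The elements of $\mathcal I^{mg'}$ have weighted order at least $mg'N$ at each $\gamma\one$. We prescribe the constant $\gamma$ at $\gamma\one$ and take $m=\lceil W/(g'N)\rceil$.
\end{proof}

Lemma 2 says nothing useful about the height of $\Theta_0$. Siegel's lemma controls most vectors of a basis, but it need not control one particular solution. We shall therefore write a substitute for $\Theta_0$ as the value of a bilinear map of large rank, so that it is enough to control most vectors on each side. From now on we assume that
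\begin{equation}\label{many}
k\ge2\qquad\text{and}\qquad\rho^k\ge k^{12d}.
\end{equation}
Since $\rho\le2$, this implies $k\ge75$ and $k\eps\ge12\log k>50$.

\begin{lemma}
For large $W$, there is $\Theta\in\K[\by]$ such that
\[
\deg\Theta\le\Bigl(1+\frac{5\eps}{16}\Bigr)W,\qquad
\ord_\alpha(\Theta-\alpha)\ge\Bigl(1-\frac{3\eps}{16}\Bigr)W\quad(\alpha\in\mathcal A),\qquad
h(\Theta)\le\frac{k^{9d}hW}{t_1}.
\]
\end{lemma}

\begin{proof}
Put
\[
\eta=\eps W/16,\qquad W'=(1+\eps/4)W,\qquad R=\lceil16(k+2)/\eps\rceil .
\]
Then $R\le k^2/2$ and $\eta R\ge(k+2)W$. Let $G$ be the set of finite sums of elements of $\mathcal A$, including the empty sum $0$. For $\gamma\in G$, let $\|\gamma\|$ be the least number of terms in such a sum. Let $\Gamma=\{\gamma\in G:\|\gamma\|\le R\}$. We have
\[
\Card\Gamma\le(R+1)^d\le k^{2d},\qquad\Card(k\Gamma)\le(kR+1)^d\le k^{3d}\le\rho^{k/4}.
\]
So Lemma 2 applies to $\Gamma$. Let $\Theta_0$ be the polynomial that it provides.

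\smallskip
\emph{Step 1: choice of a degree and a level.}
Define the \emph{level} of a polynomial $P$ to be
\[
\min_{\gamma\in G}\bigl(\ord_\gamma P+\eta\|\gamma\|\bigr).
\]
The level of a nonzero $P$ lies between $0$ and $\ord_0P\le\deg P$. Let $\mathcal V$ be the space of polynomials of degree at most $kW$, and let $n=\mathcal N(kW)$ be its dimension. Choose a basis of $\mathcal V$ adapted to both the degree and the level. The interval $[0,kW]$ contains at most $R$ multiples of $\eta$. Hence there are $D,L\in[0,kW]$ such that at least $n/R^2$ basis elements have degree in $[D,D+\eta)$ and level in $[L,L+\eta)$. Let $\mathcal V_0$ be their span and let $n_0=\dim\mathcal V_0$.

Let $\mathcal U\subset\K[\by]$ be the sum of the space of polynomials of degree less than $D$ and the space of polynomials of level at least $L+\eta$. The first of these spaces lies in $\mathcal V$. Hence $\mathcal U\cap\mathcal V$ is spanned by the basis elements of degree less than $D$ or of level at least $L+\eta$, and so $\mathcal U\cap\mathcal V_0=0$. Therefore
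\begin{equation}\label{extend}
\text{every linear form on $\mathcal V_0$ extends to a linear form on $\K[\by]$ that vanishes on $\mathcal U$.}
\end{equation}

Let $\Omega$ be the finite set of pairs $(\gamma,\be)$ with $\gamma\in G$ and $\bt\cdot\be+\eta\|\gamma\|<L+\eta$. Only elements $\gamma$ of $\Gamma$ occur in it. To a family $\lambda\in\K^\Omega$ we attach the linear form
\[
\lambda(P)=\sum_{(\gamma,\be)\in\Omega}\lambda_{\gamma,\be}\,\partial^{\be}P(\gamma\one).
\]
The polynomials of level at least $L+\eta$ form the common kernel of these forms. So every linear form that vanishes on $\mathcal U$ is of this type.

\smallskip
\emph{Step 2: two large spaces.}
Let $\mathcal E$ be the space of pairs of polynomials $(A,B)$ such that $\deg A<D+\eta$, $\deg B<D+\eta+W'$, and
\begin{equation}\label{E}
\ord_\gamma A\ge L-\eta\|\gamma\|,\qquad
\ord_\gamma(B-\gamma A)\ge L+W-\eta\|\gamma\|\qquad(\gamma\in G).
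\end{equation}
These conditions are empty for $\gamma\notin\Gamma$. Thus $(A,\Theta_0A)\in\mathcal E$ for every $A\in\mathcal V_0$.

Let $\mathcal F$ be the space of pairs $(\lambda,\mu)\in\K^\Omega\times\K^\Omega$ such that $\lambda$ vanishes on the polynomials of degree less than $D$, $\mu$ vanishes on those of degree less than $D-W'$, and
\begin{equation}\label{F}
\mu_{\gamma,\be}=\gamma\lambda_{\gamma,\be}\qquad\text{whenever }\bt\cdot\be+\eta\|\gamma\|\ge L+\eta-W .
\end{equation}
Every $\lambda$ that vanishes on $\mathcal U$ is the first member of such a pair. Indeed, take $\mu(P)=\lambda(\Theta_0P)$, that is,
\[
\mu_{\gamma,\be}=\sum_{\bff:\ (\gamma,\be+\bff)\in\Omega}\lambda_{\gamma,\be+\bff}\;\partial^{\bff}\Theta_0(\gamma\one).
\]
This form vanishes in degree less than $D-W'$, because $\deg\Theta_0\le W'$. It satisfies \eqref{F}, because $\Theta_0(\gamma\one)=\gamma$ and $\partial^{\bff}\Theta_0(\gamma\one)=0$ for $0<\bt\cdot\bff<W$.

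By \eqref{extend}, the bilinear form $\bigl((A,B),(\lambda,\mu)\bigr)\mapsto\lambda(A)$ on $\mathcal E\times\mathcal F$ has rank at least $n_0$. This is our only use of $\Theta_0$. In particular, the equations defining $\mathcal E$ and $\mathcal F$ do not involve it.

\smallskip
\emph{Step 3: a pair of small height.}
By \eqref{count}, $\mathcal N((k+2)W)\le8n$ for large $W$. So each of $\mathcal E$ and $\mathcal F$ is defined by linear equations in at most $M=16k^{2d}n$ unknowns. All monomials involved have total degree at most $T=(k+2)W/t_1$. Each coefficient of these equations is the product of an integer of absolute value at most $2^T$ and a power $\gamma^j$, with $\gamma\in\Gamma$ and $0\le j\le T+1$. Put
\[
\Lambda_v=\max\bigl(1,\max_{\alpha\in\mathcal A}|\alpha|_v\bigr).
\]
Then $\sum_v\log\Lambda_v\le h$, and $|\gamma|_v\le R^{\chi_v}\Lambda_v$ for $\gamma\in\Gamma$. Hence both matrices have height at most
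\[
h_0=(T+1)(h+\log2R).
\]
For large $W$ we have $h_0\le k^2hW/(2t_1)$.

The number $h_0$ grows linearly with $W$, while $\log M=O(\log W)$. So for large $W$, Theorem BV gives bases of $\mathcal E$ and of $\mathcal F$, in each of which the heights add up to at most $2Mh_0$. Put $h_1=16k^{2d+4}h_0$, so that $h_1\ge4Mh_0/n_0$. In each basis, fewer than $n_0/2$ vectors have height greater than $h_1$. Removing these vectors from both bases lowers the rank of the bilinear form by less than $n_0$. Hence there are $(A,B)\in\mathcal E$ and $(\lambda,\mu)\in\mathcal F$ with
\[
\lambda(A)\ne0,\qquad h_{\rm pr}(A,B)\le h_1,\qquad h_{\rm pr}(\lambda,\mu)\le h_1 .
\]

\smallskip
\emph{Step 4: convolution.}
For a polynomial $P$ put
\[
(\lambda*P)(\by)=\sum_{(\gamma,\be)\in\Omega}\lambda_{\gamma,\be}\,\partial^{\be}P(\gamma\one+\by)=\sum_{\bff}\lambda(\partial^{\bff}P)\,\by^{\bff},
\]
and define $\mu*P$ in the same way. Set
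\[
\Phi_0=\lambda*A,\qquad\Phi_1=\lambda*B-\mu*A .
\]
Then $\Phi_0(0)=\lambda(A)\ne0$. Since $\deg\partial^{\bff}P\le\deg P-\bt\cdot\bff$, the vanishing properties of $\lambda$ and $\mu$ give
\begin{equation}\label{degs}
\deg\Phi_0<\eta,\qquad\deg\Phi_1<W'+\eta .
\end{equation}
Let $\alpha\in\mathcal A$. We have
\begin{align*}
(\Phi_1-\alpha\Phi_0)(\by)={}&\sum_{\Omega}\lambda_{\gamma,\be}\,\partial^{\be}\bigl(B-(\gamma+\alpha)A\bigr)(\gamma\one+\by)\\
&+\sum_{\Omega}(\gamma\lambda_{\gamma,\be}-\mu_{\gamma,\be})\,\partial^{\be}A(\gamma\one+\by).
\end{align*}
We expand at $\by=\alpha\one$ and apply \eqref{E} at $\gamma+\alpha$, noting that $\|\gamma+\alpha\|\le\|\gamma\|+1$. By the definition of $\Omega$, each term of the first sum has order at least
\[
L+W-\eta(\|\gamma\|+1)-\bt\cdot\be>W-2\eta .
\]
By \eqref{F}, each nonzero term of the second sum has order at least
\[
L-\eta(\|\gamma\|+1)-\bt\cdot\be>W-2\eta .
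\]
Hence
\begin{equation}\label{ords}
\ord_\alpha(\Phi_1-\alpha\Phi_0)>W-2\eta\qquad(\alpha\in\mathcal A).
\end{equation}

Let $\by^{\bff}$ be a monomial of largest weight in $\Phi_0$. Then $\bt\cdot\bff<\eta$, and $\varphi=\partial^{\bff}\Phi_0$ is a nonzero constant. Put
\[
\Theta=\varphi^{-1}\,\partial^{\bff}\Phi_1 .
\]
By \eqref{degs} and \eqref{ords}, we have $\deg\Theta<W'+\eta$ and $\ord_\alpha(\Theta-\alpha)>W-3\eta$. These are the first two assertions.

The number $\varphi$ and the coefficients of $\partial^{\bff}\Phi_1$ are bilinear forms in $(A,B)$ and $(\lambda,\mu)$, each with at most $M^2$ terms. Every coefficient of these forms is, up to sign, a product of multinomial coefficients, at most $4^T$ in all, times a power $\gamma^j$ with $\gamma\in\Gamma$ and $j\le T$. So for large $W$,
\[
h(\Theta)\le2h_1+2\log M+T(h+\log4R)\le3h_1\le\frac{24k^{2d+6}hW}{t_1}\le\frac{k^{9d}hW}{t_1}.\qedhere
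\]
\end{proof}

\begin{lemma}
Assume \eqref{spaced}, \eqref{many} and $t_1\ge k^{12d}h$. Then the intervals $[t_i,\rho t_i]$, $1\le i\le k$, cannot all be covered.
\end{lemma}

\begin{proof}
Suppose that $\beta_i$ covers $[t_i,\rho t_i]$ for each $i$. For a large integer $W$, let $\Theta$ be given by Lemma 3, and put $\xi_W=\Theta(\beta_1,\dots,\beta_k)$. The total degree of $\Theta$ is at most $2W/t_1$. Let $|\Theta|_v$ be the maximum of $1$ and the absolute values of its coefficients, and put
\[
r_v(W)=\log|\Theta|_v+\frac{2W}{t_1}\bigl(\log\Lambda_v+\chi_v\log2\bigr)+2\chi_v\log\mathcal N(2W).
\]
These numbers are nonnegative, and for large $W$
\[
\sum_vr_v(W)\le\frac{2k^{9d}hW}{t_1}\le\frac{2W}{k^3}\le\frac{\eps W}{100}.
\]
For $v\notin S$ we estimate the monomials of $\Theta$ directly. For $v\in S$ we use the Taylor expansion of $\Theta-\alpha_v$ at $\alpha_v\one$, together with $\rho(1-3\eps/16)\ge1+10\eps/16$. This gives
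\begin{align}
\log|\xi_W|_v&\le r_v(W)+c_v(1+5\eps/16)W&&(v\notin S),\notag\\
\log|\xi_W-\alpha_v|_v&\le r_v(W)-c_v(1+10\eps/16)W&&(v\in S).\label{close}
\end{align}
If $\xi_{W+1}\ne\xi_W$, the product formula for their difference yields
\[
0\le\log2+\frac{\eps(2W+1)}{100}+\Bigl(1+\frac{5\eps}{16}\Bigr)(W+1)-\Bigl(1+\frac{10\eps}{16}\Bigr)W,
\]
which is false for large $W$. Hence $\xi_W$ is eventually equal to a fixed $\xi\in\K$.

Let $S'$ be the set of $v\in S$ with $\alpha_v\ne\xi$. Summing \eqref{close} over $S'$, dividing by $W$ and letting $W$ tend to infinity, we get $\sum_{v\in S'}c_v\le\eps/100$. In particular $S'\neq S$. So $\xi\in\mathcal A$, and therefore $\beta_1\ne\xi$. Now $|\beta_1-\xi|_v$ is at most
\[
\exp(-c_v\rho t_1)\ \ (v\in S\setminus S'),\qquad
3^{\chi_v}\Lambda_v\ \ (v\in S'),\qquad
2^{\chi_v}\Lambda_v\exp(c_vt_1)\ \ (v\notin S).
\]
The product formula gives
\[
0\le\log3+h+t_1-(1-\eps/100)\rho t_1\le\log3+h-\eps t_1/2 .
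\]
This is impossible, since $k\eps>50$ and $t_1\ge k^{12}h$.
\end{proof}

\begin{proof}[Proof of Theorem 4]
Put $n=(10dk)^2$ and $\rho=n^{12d/n}$. Then
\[
0<\log\rho\le0.24\,\frac{\log(10dk)}{dk}<\log2 .
\]
Remove from the given intervals all points below $t_0=n^{12d}h$. Cut what remains of each interval into consecutive intervals of the form $[t,\rho t]$ and one remainder, whose endpoints have ratio less than $\rho$. All the intervals $[t,\rho t]$ so obtained are covered. By Lemma 4, applied with $n$ in place of $k$, there are fewer than $n$ of them. (That lemma does not require the covering elements to be distinct.) Since the given intervals lie in $[1,\infty)$, we get
\[
\prod_{i=1}^k\frac{u_i}{t_i}\le t_0\,\rho^{\,n+k}=h\,n^{12d(2+k/n)}\le h\,n^{25d}=h\,(10dk)^{50d}.\qedhere
\]
\end{proof}

With the same notation, we deduce a counting statement.

\begin{theorem}
Let $0<\eps\le1$. The number of elements of $\K\setminus\mathcal A$ that cover $[t,(1+\eps)t]$ for some $t\ge2/\eps$ is at most
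\[
\frac6\eps\Bigl(\log h+50d\log\frac{3000d^2}\eps\Bigr).
\]
\end{theorem}

\begin{proof}
Take $k$ distinct such elements, and choose a parameter $t$ for each. If two of them have parameters $t\le t'$, the product formula for their difference gives $0\le\log2-(1+\eps)t+t'$. Hence $t'\ge(1+\eps/2)t$. So the $k$ intervals $[t,(1+\eps/2)t]$ have disjoint interiors, and Theorem 4 gives
\[
k\eps/3\le\log h+50d\log(10dk).
\]
It remains to apply the inequality $\log k\le\log x+k/x$ with $x=300d/\eps$.
\end{proof}

\section{Proofs of Theorems 1 to 3}

We first specialize Section 4 to rational approximations. Let $\alpha$ be real algebraic of degree $d\ge2$. Let $\K\subset\C$ be the normal closure of $\Q(\alpha)$, and let $S$ be its set of infinite places. Each $v\in S$ is given by an automorphism $\sigma_v$ of $\K$. We put $\alpha_v=\sigma_v^{-1}(\alpha)$ and $c_v=\chi_v$. For rational $\beta$ we then have $|\beta-\alpha_v|_v=|\beta-\alpha|^{c_v}$.

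Suppose that numbers $c_\ell\ge0$ are given for the primes $\ell$, almost all zero and with sum $1$. For $v$ above $\ell$, put $c_v=c_\ell[\K_v:\Q_\ell]/[\K:\Q]$. A rational number $\beta$ does not lie in $\mathcal A$, and it covers $[t,u]$ as soon as
\[
|\alpha-\beta|\le\exp(-u)\qquad\text{and}\qquad|\beta|_\ell\le\exp(c_\ell t)\ \text{ for every prime }\ell .
\]
Theorems 4 and 5 apply with $h=d(1+h(\alpha))$.

\begin{proof}[Proof of Theorem 1]
Take $c_\ell=-\log|b|_\ell/\log b$. A solution $p/b^n$ of \eqref{rid} with $t=n\log b\ge2/\eps$ covers $[t,(1+\eps)t]$. Such solutions are counted by Theorem 5. The other solutions have $n<3/\eps$, and each $n$ allows at most two values of $p$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
We start with \eqref{upper}. There are at most $(1+6/\eps)^s$ denominators $q$ with $\log q<4/\eps$, and each allows at most two numerators.

Now let $p/q$ have excess at least $\eps$, with $\log q\ge4/\eps$. Put $m=\lceil4s/\eps\rceil$. The numbers $x_\ell=-\log|q|_\ell/\log q$, for $\ell\in\mathcal P$, add up to $1$. So there are integers $m_\ell\ge mx_\ell$ with $\sum_{\ell\in\mathcal P} m_\ell=m+s$. Put $c_\ell=m_\ell/(m+s)$ for $\ell\in\mathcal P$, and $c_\ell=0$ otherwise. With $t=(1+s/m)\log q$, we have $|p/q|_\ell\le\exp(c_\ell t)$ for all $\ell$, and
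\[
(1+\eps/2)t\le(1+\eps/2)(1+\eps/4)\log q\le(1+\eps)\log q .
\]
Thus $p/q$ covers $[t,(1+\eps/2)t]$, and $t\ge4/\eps$. There are at most $(m+s+1)^{s-1}$ possible families $(c_\ell)$. Applying Theorem 5 to each of them, with $\eps/2$ in place of $\eps$, we get \eqref{upper}. By summing over dyadic ranges of the excess, it follows that the series converges for $\tau>s$.

For the lower bound we use only that $\alpha$ is irrational. Let $Q$ run through the positive integers composed of primes in $\mathcal P$, and let $\beta(Q)$ be the multiple of $1/Q$ nearest to $\alpha$. Write $\beta(Q)=p/q$ in lowest terms. Then $q>1$ for all $Q$ beyond some $Q_0$. From $|\alpha-p/q|\le1/(2Q)$ we get
\begin{equation}\label{mult}
\log(Q/q)+\log2\le\ex(p/q)\log q .
\end{equation}
In particular $\ex(p/q)\ge\eps$ if $Q\le2^{1/\eps}$.

For a given $p/q$, inequality \eqref{mult} leaves at most $\ex(p/q)\log q/\log2$ possibilities for the exponent of each prime of $\mathcal P$ in the integer $Q/q$. Since $Q\ge q$, we obtain
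\[
\sum_{Q:\ \beta(Q)=p/q}(\log Q)^{-s}\le\Bigl(\frac{\ex(p/q)}{\log2}\Bigr)^s .
\]
For large $x$, the number of $Q$ with $x<\log Q\le2x$ is $\gg x^s$. Hence, as $\eps$ tends to $0$,
\[
\sum_{\ex(p/q)\ge\eps}\ex(p/q)^s\ \gg\sum_{Q_0<Q\le2^{1/\eps}}(\log Q)^{-s}\ \gg\ \log(1/\eps).
\]
So the series diverges for $\tau=s$, and then also for $\tau<s$. If $N_{\mathcal P}(\alpha,\eps)$ were $o(\eps^{-s})$, partial summation would make the left-hand side $o(\log(1/\eps))$. This proves \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Let $2=n_0<n_1<\dots<n_k=N$, where $n_1,\dots,n_{k-1}$ are the indices $j$ with $2<j<N$ and $a_j\ne a_{j+1}$. For each $i$, the digits $a_j$ with $n_{i-1}<j\le n_i$ are equal. Keep the first $n_{i-1}$ digits of $\alpha$, and then repeat this common digit forever. The resulting number $\alpha_i$ satisfies $|\alpha-\alpha_i|\le b^{-n_i}$, and $(b-1)\alpha_i$ is an integer multiple of $b^{-n_{i-1}}$.

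We apply Theorem 4 to the algebraic number $(b-1)\alpha$, with the $c_\ell$ used for Theorem 1. Whenever $n_i-1>n_{i-1}$, the number $(b-1)\alpha_i$ covers $[n_{i-1}\log b,(n_i-1)\log b]$. Since $n_i\ge i+2$, we get
\[
\frac N{k+2}\le\frac N2\prod_{i=1}^k\Bigl(1-\frac1{n_i}\Bigr)=\prod_{i=1}^k\frac{n_i-1}{n_{i-1}}\le h\,(10dk)^{50d}.
\]
Hence $k\gg N^{1/(51d)}$.
\end{proof}

\section{Approximation to $p$-adic numbers}

Theorem 5 makes no distinction between finite and infinite places. It therefore also counts the long runs of zeros in the Hensel expansion of an algebraic number.

\begin{thmB}
Let $p$ be a prime number, let $\alpha\in\Q_p$ be algebraic of degree $d\ge2$, and let $0<\eps\le1$. The number of integers $x$ with $|x|\ge2$ and $|\alpha-x|_p\le|x|^{-1-\eps}$ is at most
\[
\frac C\eps\Bigl(d\log\frac{2d}\eps+\log\bigl(1+h(\alpha)\bigr)\Bigr),
\]
where $C$ is an absolute constant.
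\end{thmB}

\begin{proof}
Let $\K$ be the normal closure of $\Q(\alpha)$ in $\overline\Q_p$, and let $S$ be the set of places above $p$. Each $v\in S$ is given by an automorphism $\sigma_v$ of $\K$. Put $\alpha_v=\sigma_v^{-1}(\alpha)$ and $c_v=[\K_v:\Q_p]/[\K:\Q]$ for $v\in S$, and put $c_v=\chi_v$ for $v\notin S$. A solution $x$ with $t=\log|x|\ge2/\eps$ covers $[t,(1+\eps)t]$, so Theorem 5 counts these solutions.

Two solutions of the same sign with $|x|<|x'|$ satisfy $|x'|-|x|\ge|x'-x|_p^{-1}\ge|x|$. Hence there are at most $6/\eps$ solutions with $\log|x|<2/\eps$.
\end{proof}

\section{Concluding remarks}

The right-hand side in Theorem 4 must grow like a power of $k$, even for approximations of arbitrarily large height. The equation $b^2-5f^2=4$ has infinitely many solutions in positive integers, and each of them gives
\[
\sqrt5=\frac{5f}b\Bigl(1-\frac4{b^2}\Bigr)^{-1/2}=\frac{5f}b\sum_{j\ge0}\binom{2j}jb^{-2j}.
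\]
The partial sum over $j\le m$ is an integer multiple of $b^{-2m-1}$, and it differs from $\sqrt5$ by $O_m(b^{-2m-2})$. Take $m=0,\dots,k-1$ and let $b$ tend to infinity. We obtain covered intervals for which the product in Theorem 4 tends to
\[
\prod_{m=0}^{k-1}\frac{2m+2}{2m+1}>\sqrt k .
\]
The same example shows that \eqref{rid} can have about $1/(2\eps)$ solutions, all with denominators as large as we please. We do not know whether the factor $\log(1/\eps)$ can be removed from Theorems 1 and 2.

The linear dependence on $d$ comes from the number of sums of conjugates of $\alpha$ in Lemma 3. For this reason our results do not give the transcendence of numbers such as $\sum_n b^{-n^3}$, and they do not settle the conjecture on morphic numbers stated in \cite{AB}.

Finally, the proof needs the denominators of the approximations to be distributed among the places in fixed proportions $c_v$. This is what allows the weighted degree of $\Theta$ to control the denominator of $\Theta(\beta_1,\dots,\beta_k)$. The method therefore does not apply as it stands to Roth's theorem with arbitrary denominators. Nor does it apply to the denominators $b^r(b^m-1)$ through which block complexity is studied in \cite{AB,BE,Ste}.

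\end{document}
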